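# Two edge-disjoint paths in a planar digraph: NP-completeness and a dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-complete to decide whether a planar digraph contains an $s$–$t$ path and a $t$–$s$ path with no common arc. Hence Edge-Disjoint Paths is NP-complete on planar digraphs for every fixed number $k\ge2$ of terminal pairs. This settles a long-standing problem stated by Schrijver, by Naves and Sebő, and by Cygan, Marx, Pilipczuk and Pilipczuk. More generally, we classify the directed problem for every fixed demand pattern and every minor-closed graph class. It is polynomial if all demands share a source, all demands share a sink, or the class has bounded treewidth. It is NP-complete in every other case.

## 1. Introduction

In Edge-Disjoint Paths (EDP) we are given a graph and $k$ terminal pairs, and must connect the pairs by edge-disjoint paths. Ganian and Ordyniak [7] asked which structural properties of the graph make EDP tractable when the terminals may be placed arbitrarily. They stressed that structure sufficient for Vertex-Disjoint Paths (VDP) can be insufficient for EDP.

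Their work concerns undirected graphs with unbounded $k$, since the undirected problem is polynomial for each fixed $k$ [12]. We study their question for digraphs. There it is already nontrivial for $k=2$, because two pairs are NP-complete in general digraphs [6]. Its most prominent unresolved case has been that of planar digraphs.

### Previous results

On planar digraphs, VDP is polynomial for fixed $k$ by a theorem of Schrijver [13]. It is even fixed-parameter tractable, by a theorem of Cygan, Marx, Pilipczuk and Pilipczuk [5]. These algorithms do not apply to EDP, because edge-disjoint paths can cross at a vertex. Directed EDP is polynomial for fixed $k$ on acyclic digraphs [6] and fixed-parameter tractable on Eulerian instances [2].

The known lower bounds for EDP on planar digraphs all need an unbounded number of paths.

- Vygen [16] proved NP-completeness on planar acyclic digraphs.
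- Müller [8] proved NP-completeness with two classes of parallel demands. Naves [9] strengthened this to two opposite classes, $s\to t$ and $t\to s$, with $s$ and $t$ on one face. In both results the multiplicities are part of the input.
- Chitnis [3] proved W[1]-hardness in $k$ on planar acyclic digraphs, and excluded time $f(k)n^{o(k)}$ under the Exponential Time Hypothesis.

These results leave room for a polynomial algorithm for each fixed $k$. That question is stated as open in [5]. Schrijver [14] singles out the case of one $s$–$t$ path and one $t$–$s$ path, known as the *round-trip problem* [10].

### New results

For integers $p,q\ge1$, a **$(p,q)$-round trip** consists of $p$ paths from $s$ to $t$ and $q$ paths from $t$ to $s$, all pairwise arc-disjoint. Paths are always directed and simple.

**Theorem 1.** *For all fixed $p,q\ge1$, it is NP-complete to decide whether a planar digraph has a $(p,q)$-round trip between two given vertices $s,t$. This holds even if $s$ has out-degree $p$ and in-degree $q$, $t$ has in-degree $p$ and out-degree $q$, and all other vertices have in-degree and out-degree at most two.*

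The case $p=q=1$ settles the round-trip problem. The general case gives a classification.

Let $H$ be a fixed loopless digraph, possibly with parallel arcs. An instance of $\mathrm{EDP}(H)$ is a digraph $D$ with an injection $\pi:V(H)\to V(D)$. It asks for arc-disjoint paths, one from $\pi(u)$ to $\pi(v)$ for each arc $uv$ of $H$. Call $H$ a *star* if all its arcs have the same tail or all have the same head.

**Theorem 2.** *Let $\mathcal C$ be a minor-closed class of graphs. On digraphs whose underlying simple graph belongs to $\mathcal C$, the problem $\mathrm{EDP}(H)$ is polynomial if $H$ is a star or $\mathcal C$ has bounded treewidth. Otherwise it is NP-complete.*

Thus every fixed demand pattern that is hard for EDP on general digraphs remains hard on planar digraphs. For VDP, planarity makes every fixed pattern polynomial.

**Corollary 3.** *The following problems are NP-complete.*

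1. *For each fixed $k\ge2$, EDP with $k$ pairs on planar digraphs of in-degree and out-degree at most two, with distinct terminals of total degree one.*
2. *The round-trip problem on orientations of full rectangular grids.*
3. *Deciding whether a planar digraph contains an immersion of the digraph with two vertices and three arcs in each direction.*

The degree bound in part 1 is sharp unless P = NP. With such terminals and total degree at most three, arc-disjoint paths are vertex-disjoint, so [13] applies.

### Idea of the proof

A round trip exists exactly when some connected Eulerian subdigraph contains $s$ and $t$. This reformulation is standard [10].

We build a digraph on an annulus, with $s$ on the inner boundary and $t$ on the outer boundary. The intended Eulerian subdigraph is a chain of concentric cycles, each touching the next. Consecutive cycles can touch in several places, and each choice forces one of them into a particular lane. Bottlenecks elsewhere on the annulus make certain distant choices incompatible.

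The bottlenecks also create many shortcuts between cycles, and the main task is to show that these cannot help. We do this by counting inversions between outgoing and returning paths. The count forces every solution to use the entire chain.

## 2. A selection problem

An instance of **Quadrant Selection** has vertices $1,\dots,m$ and two edge sets $E^+$ and $E^-$, regarded as disjoint. We write edges as $ij$ with $i<j$. Each of the two sets is *noncrossing*: it contains no edges $ij,i'j'$ with $i<i'<j<j'$.

The edges at a vertex $i$ fall into four *quadrants*. For $\sigma\in\{+,-\}$, let $\mathrm{Up}^\sigma(i)$ be the set of edges of $E^\sigma$ joining $i$ to larger vertices. Let $\mathrm{Down}^\sigma(i)$ be the set joining $i$ to smaller vertices.

A *selection* chooses one nonempty quadrant at every vertex. The vertex *claims* all edges of that quadrant. The selection is *valid* if no edge is claimed by both its ends. The problem asks whether a valid selection exists.

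**Lemma 4.** *Quadrant Selection is NP-hard.*

*Proof.* We reduce from Planar Monotone Rectilinear 3-SAT, which is NP-complete by de Berg and Khosravi [1]. Each clause has at most three literals, either all positive or all negative. The input includes a crossing-free drawing in which the variables are disjoint segments of a horizontal line. Positive clauses lie above the line, negative clauses lie below it, and vertical legs join clauses to their variables.

Repeatedly remove any variable that does not occur with both signs, together with its clauses. This preserves satisfiability, and we may assume that some clause remains. By duplicating legs, and hence repeating literals, give every clause exactly three legs.

Call the end of a leg on the line a *foot*. Choose a point $c_z$ in the segment of each variable $z$. Slide its positive feet to the left of $c_z$ and its negative feet to the right, keeping the order among feet of the same sign. The vertices of our instance are the feet and the points $c_z$, numbered from left to right. The edges are as follows.

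- A clause with feet $u<v<w$ gives two *clause edges* $uv$ and $vw$. They belong to $E^+$ for a positive clause and to $E^-$ for a negative clause.
- Each foot of $z$ is joined to $c_z$ by a *variable edge*. It belongs to $E^-$ for a positive foot and to $E^+$ for a negative foot.

The feet of two clauses on the same side of the line do not alternate, so clause edges in the same set do not cross. A variable edge in $E^+$ spans only $c_z$ and negative feet of $z$. All edges of $E^+$ at these vertices have $c_z$ as an end, so the variable edge crosses nothing. The same argument applies to $E^-$.

The vertex $c_z$ has exactly two choices: claim the edges to all its negative feet, or claim those to all its positive feet. Interpret these as $z$ being true and false, respectively. A foot can then claim its variable edge without conflict exactly when its literal is true.

Every nonempty quadrant at a foot is a single edge. A clause has three feet but only two clause edges. In a valid selection, one of its feet must therefore claim a variable edge, and the clause is satisfied.

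Conversely, given a satisfying assignment, let one true foot of each clause claim its variable edge. Each of the other two feet claims the clause edge leading from it towards that foot. This selection is valid. ∎

## 3. The construction

Fix $p,q\ge1$ and an instance $(m,E^+,E^-)$. Put $L=4m+2$. We use *lanes* $1,\dots,L$, numbered from bottom to top. For $1\le r\le 2m+1$, *track* $r$ is the pair of lanes $\{2r-1,2r\}$.

A *sector* is a digraph drawn without crossings in a rectangle. It has inputs $x_1,\dots,x_L$ on the left and outputs $y_1,\dots,y_L$ on the right. Within the sector, an input has no incoming arc and at most one outgoing arc. An output has no outgoing arc and at most one incoming arc.

We use three kinds of sector: pinch layers, spokes and walls.

### 3.1 Pinch layers and spokes

A *pinch* on adjacent lanes $\{h,h+1\}$ has two new vertices $u,v$ and the arcs
$$x_h\to u,\qquad x_{h+1}\to u,\qquad u\to v,\qquad v\to y_h,\qquad v\to y_{h+1}.$$
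A family of arc-disjoint paths can traverse a pinch at most once. That traversal may use either input and either output.

A *pinch layer* has pinches on specified disjoint pairs of adjacent lanes. Every other lane $h$ consists of the arc $x_h\to y_h$.

A *spoke* has a path $x_h\to v_h\to y_h$ in each lane. An *upward spoke* also has all arcs $v_h\to v_{h+1}$. A *downward spoke* instead has all arcs $v_{h+1}\to v_h$.

### 3.2 Boxes and walls

For $1\le r\le2m$, the *box* $X_r$ occupies tracks $r$ and $r+1$. It contains two directed paths
$$x_{2r+1}\,a_1\cdots a_6\,y_{2r+1}\qquad\text{and}\qquad x_{2r}\,b_1\cdots b_6\,y_{2r}.$$
These are joined by arcs $a_\ell\to b_\ell$ for odd $\ell$ and $b_\ell\to a_\ell$ for even $\ell$. The box also contains some of the four *corner arcs* shown below.

```
lane 2r+2  ------- NW -------+     +------- NE ------->
                             v     |
lane 2r+1  ---> a1 -> a2 -> a3 -> a4 -> a5 -> a6 ----->
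                 |     ^     |     ^     |     ^
                 v     |     v     |     v     |
lane 2r    ---> b1 -> b2 -> b3 -> b4 -> b5 -> b6 ----->
                       ^                 |
lane 2r-1  ---- SW ----+                 +---- SE ---->
```

The corner arcs are
$$\mathrm{SW}:x_{2r-1}\to b_2,\quad \mathrm{NW}:x_{2r+2}\to a_3,\quad \mathrm{NE}:a_4\to y_{2r+2},\quad \mathrm{SE}:b_5\to y_{2r-1}.$$

Vertex $i$ of the selection instance corresponds to the two boxes $X_{2i-1}$ and $X_{2i}$. The box $X_{2i-1}$ always has its NW corner, and $X_{2i}$ always has its SE corner. Four further corners *represent* the quadrants of $i$:

| Quadrant | Representing corner | Lane |
|---|---|---|
| $\mathrm{Up}^+(i)$ | NE of $X_{2i-1}$ | $4i$ |
| $\mathrm{Down}^+(i)$ | SE of $X_{2i-1}$ | $4i-3$ |
| $\mathrm{Up}^-(i)$ | NW of $X_{2i}$ | $4i+2$ |
| $\mathrm{Down}^-(i)$ | SW of $X_{2i}$ | $4i-1$ |

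A representing corner is present exactly when its quadrant is nonempty. No other corners are present.

**Lemma 5.** *Every box $X_r$ has the following properties.*

1. *It contains at most two arc-disjoint input–output paths.*
2. *If two such paths share a vertex, one of them uses a corner.*
3. *For each present corner, there are two such paths that share a vertex and use that corner and no other. The lower path starts and ends in track $r$, and the upper path starts and ends in track $r+1$.*

*Proof.* Every input–output path uses $a_3a_4$ or $b_3b_4$, which proves (1).

Without the corners, every $a_\ell$ and $b_\ell$ has total degree three. Each is incident with at most one corner. A vertex shared by two paths needs four used arcs, which proves (2).

For (3), use the following paths.

| Corner | Lower path | Upper path |
|---|---|---|
| SW | $x_{2r-1}b_2b_3b_4b_5b_6y_{2r}$ | $x_{2r+1}a_1b_1b_2a_2a_3a_4a_5a_6y_{2r+1}$ |
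| NW | $x_{2r}b_1b_2a_2a_3b_3b_4b_5b_6y_{2r}$ | $x_{2r+2}a_3a_4a_5a_6y_{2r+1}$ |
| NE | $x_{2r}b_1b_2b_3b_4a_4a_5b_5b_6y_{2r}$ | $x_{2r+1}a_1a_2a_3a_4y_{2r+2}$ |
| SE | $x_{2r}b_1b_2b_3b_4b_5y_{2r-1}$ | $x_{2r+1}a_1a_2a_3a_4a_5b_5b_6a_6y_{2r+1}$ |

The shared vertices are $b_2,a_3,a_4,b_5$, respectively. ∎

The *even wall* is the sector consisting of $X_2,X_4,\dots,X_{2m}$ and the path $x_1\to s\to y_1$. It has no arcs in lane $2$.

The *odd wall* consists of $X_1,X_3,\dots,X_{2m-1}$ and the path $x_L\to t\to y_L$. It has no arcs in lane $L-1$.

### 3.3 Layers for the edges

For an edge $e=ij$, define an interval of lanes
$$I_e=\begin{cases}[4i,\ 4j-3]&\text{if }e\in E^+,\\ [4i+2,\ 4j-1]&\text{if }e\in E^-.\end{cases}$$
Its two end lanes are those of the corners representing the two quadrants that contain $e$. Its bottom lane is even, its top lane is odd, and $|I_e|=4(j-i)-2$.

We associate two pinch layers with $e$.

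- The layer $M_e$ pinches every track contained in $I_e$. These tracks cover all of $I_e$ except its two end lanes.
- The layer $N_e$ pinches every pair $\{2r,2r+1\}$ contained in $I_e$. These $2(j-i)-1$ pairs partition $I_e$.

### 3.4 Assembly

Arrange the following sectors cyclically, identifying the outputs of each with the inputs of the next.

1. The even wall.
2. The *link*, a layer that pinches exactly the odd-numbered tracks.
3. The odd wall.
4. For each $e\in E^+$, in nondecreasing order of $|I_e|$, the layer $M_e$ followed by $N_e$.
5. A layer that pinches every track, followed by $p-1$ upward spokes and $q-1$ downward spokes.
6. For each $e\in E^-$, in nonincreasing order of $|I_e|$, the layer $N_e$ followed by $M_e$.

For each upward spoke, add the arcs $s\to v_1$ and $v_L\to t$. For each downward spoke, add $t\to v_L$ and $v_1\to s$. Call the resulting digraph $D$.

The sectors form an annulus. We can draw $s$ and all spoke vertices $v_1$ on its inner boundary, and $t$ and all spoke vertices $v_L$ on its outer boundary. The added arcs form one star inside the annulus and one outside it. Hence $D$ is planar.

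The digraph has the degrees stated in Theorem 1. Its size is $O\big(m(|E^+|+|E^-|+p+q)\big)$, and it can be built in polynomial time.

Because $E^+$ and $E^-$ are noncrossing, two intervals from the same edge set are nested or disjoint. The order of the layers therefore gives the following property.

> **Isolation.** If $e\in E^+$, no pinch between the odd wall and $N_e$ joins a lane of $I_e$ to a lane outside $I_e$. If $e\in E^-$, the same holds between $N_e$ and the even wall.

Indeed, any such pinch lies within an interval $I_f$ from the same edge set with $|I_f|\le|I_e|$. That interval is contained in $I_e$ or disjoint from it.

## 4. A valid selection gives a round trip

**Lemma 6.** *If a valid selection exists, then $D$ has a $(p,q)$-round trip.*

*Proof.* Assign one corner to each box as follows.

- If $i$ selects a quadrant in $E^+$, assign the representing corner to $X_{2i-1}$ and SE to $X_{2i}$.
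- If $i$ selects a quadrant in $E^-$, assign the representing corner to $X_{2i}$ and NW to $X_{2i-1}$.

We construct arc-disjoint directed cycles $C_1,\dots,C_{2m+1}$. Each $C_r$ goes once around the annulus and crosses every sector boundary in track $r$.

*Walls.* In $X_r$, let $C_r$ and $C_{r+1}$ follow the lower and upper paths of Lemma 5(3) for the assigned corner. Let $C_1$ pass through $s$ and $C_{2m+1}$ through $t$.

*Link.* In an odd track, the pinch joins the required lanes. The cycle $C_{2i}$ leaves $X_{2i}$ and enters $X_{2i-1}$ in the same lane. This lane is $4i-1$ if $i$ selects a quadrant in $E^+$, and $4i$ otherwise. So $C_{2i}$ passes straight through the link.

*Part 4.* We extend the cycles forwards from the odd wall. They change lanes only at pinches of the layers $M_e$. Each such pinch belongs to a single track, so it is used by only one cycle.

Consider $e=ij\in E^+$. By isolation, the tracks containing the two end lanes of $I_e$ are not pinched before $N_e$. Hence, on entering $N_e$, the bottom lane of $I_e$ is used exactly when $i$ claims $e$. The top lane is used exactly when $j$ claims $e$.

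If $i$ does not claim $e$, use $M_e$ to put the cycle of every track contained in $I_e$ into its odd lane. All used lanes of $I_e$ are then odd.

If $i$ claims $e$, then $j$ does not. Put those cycles into their even lanes. All used lanes of $I_e$ are then even.

In both cases each pinch of $N_e$ receives at most one cycle. All cycles can therefore pass through $N_e$ without changing lanes.

*Part 6.* Apply the same argument to $E^-$, extending the cycles backwards from the even wall.

*Part 5.* The first layer lets each cycle move to the lane required by part 6. The cycles then pass horizontally through the spokes.

The cycles are now defined and arc-disjoint. Since $C_r$ meets $C_{r+1}$ in $X_r$, their union is a connected Eulerian digraph containing $s$ and $t$. Split an Euler tour into an $s$–$t$ trail and a $t$–$s$ trail, and shorten both to paths.

No vertical spoke arc has been used, nor any arc joining a spoke to $s$ or $t$. These arcs supply the other $p-1$ paths from $s$ to $t$ and the other $q-1$ paths from $t$ to $s$. ∎

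## 5. A round trip gives a valid selection

Fix an arbitrary $(p,q)$-round trip in $D$. Colour its $s$–$t$ paths red and its $t$–$s$ paths blue. By the degrees of $s$ and $t$, every arc leaving $s$ or entering $t$ is red. Every arc leaving $t$ or entering $s$ is blue.

The *load* of a box is the total number of times the paths traverse it. By Lemma 5, the load is at most two. Call a box *active* if it has two traversals and they share a vertex.

The link does not connect different tracks. Let $n_r$ be the number of traversals of the link in track $r$.

**Lemma 7 (rigidity).** *Every box is active, and $n_r=1$ for every track $r$.*

*Proof.* Each vertex on a boundary between two sectors is used by at most one path. Read the colours of the used vertices from bottom to top. This gives a word $w$ over $\{\mathsf R,\mathsf B\}$. Define
$$\Phi(w)=\#\{(g,h):g<h,\ w_g=\mathsf B,\ w_h=\mathsf R\}.$$
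Exchanging two adjacent letters changes $\Phi$ by at most one. We follow $\Phi$ once around the annulus.

**Pinch layers.** Each pinch is traversed at most once and joins adjacent lanes. The word does not change.

**Spokes.** We show that a spoke preserves the length of the word and does not increase $\Phi$. This step is not needed when $p=q=1$.

Consider an upward spoke. Let $\alpha_h$ and $\omega_h$ be the colours of $x_hv_h$ and $v_hy_h$. Let $\gamma_h$ be the colour of $v_hv_{h+1}$, where $v_0=s$ and $v_{L+1}=t$. An unused arc contributes the empty word. We have $\gamma_0=\gamma_L=\mathsf R$.

For $0\le h\le L$, put
$$w^{(h)}=\omega_1\cdots\omega_h\,\gamma_h\,\alpha_{h+1}\cdots\alpha_L .$$
Each colour is conserved at $v_h$, so $\omega_h\gamma_h$ is a rearrangement of $\gamma_{h-1}\alpha_h$. Passing from $w^{(h-1)}$ to $w^{(h)}$ can therefore increase $\Phi$ only by replacing $\mathsf{RB}$ with $\mathsf{BR}$. This increases it by one and requires $\alpha_h=\mathsf B$.

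Let $w_{\rm in}$ and $w_{\rm out}$ be the input and output words. Then $w^{(0)}=\mathsf R\,w_{\rm in}$ and $w^{(L)}=w_{\rm out}\,\mathsf R$. In particular, the input and output words have the same length and the same number $b$ of blue letters. It follows that
$$\Phi(w_{\rm out})+b=\Phi(w^{(L)})\le\Phi(w^{(0)})+b=\Phi(w_{\rm in})+b.$$

Reversing a word and exchanging the two colours preserves $\Phi$. This symmetry gives the same conclusion for a downward spoke.

**Boxes.** Two vertex-disjoint paths crossing a rectangle from left to right keep their vertical order. Hence an inactive box does not change the word. An active box can at most exchange two adjacent letters, so it increases $\Phi$ by at most one.

**Terminals.** The vertex $s$ changes the first letter from $\mathsf B$ to $\mathsf R$. The vertex $t$ changes the last letter from $\mathsf R$ to $\mathsf B$.

All the operations above preserve length, so all boundary words have a common length $W$. Suppose the word entering the even wall has $\rho$ red and $\beta$ blue letters. The change at $s$ decreases $\Phi$ by $\rho$. The word entering the odd wall has $\beta-1$ blue letters, so the change at $t$ decreases $\Phi$ by $\beta-1$. Together the terminals decrease $\Phi$ by $W-1$.

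**The count.** Let $A$ be the number of active boxes. The total change of $\Phi$ around the annulus is zero, so
$$A\ge W-1.$$
In each wall, one of the $W$ used inputs leads to the terminal, and the other $W-1$ lead into boxes. Therefore
$$2A\le\sum_{r=1}^{2m}\operatorname{load}(X_r)=2(W-1).$$
Both inequalities must be equalities. In particular, **every box of positive load is active**.

Track $1$ of the even wall contains only the path through $s$, so $n_1=1$. Each box is adjacent to the link, which gives
$$\operatorname{load}(X_r)=n_r+n_{r+1}.$$
If $n_r=1$, then $X_r$ has positive load. It is therefore active and has load two, so $n_{r+1}=1$. Induction on $r$ proves the lemma. ∎

**Lemma 8.** *A valid selection exists.*

*Proof.* By Lemmas 7 and 5(2), every box has a used corner.

The NW corner of $X_{2i-1}$ and the SE corner of $X_{2i}$ cannot both be used. They lie in lanes $4i$ and $4i-1$, which pass straight through the link, so using both would give $n_{2i}=2$.

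Hence one of these two boxes has a used corner that represents a nonempty quadrant of $i$. Select one such quadrant for each $i$.

Suppose that both ends of $e=ij\in E^+$ claim $e$. Count the used lanes of $I_e$ at the outputs of the odd wall. Both end lanes are used. The remaining lanes of $I_e$ are exactly those of the $j-i-1$ boxes $X_{2\ell-1}$ with $i<\ell<j$. Each of these boxes has load two. The number of used lanes is therefore
$$2+2(j-i-1)=2(j-i).$$

By isolation, this number is unchanged on reaching $N_e$. But all lanes of $I_e$ enter the $2(j-i)-1$ pinches of $N_e$, and each pinch can be traversed only once. This is a contradiction.

For $e\in E^-$, make the same count at the inputs of the even wall and follow the lanes backwards to $N_e$. Thus no edge is claimed by both its ends. ∎

**Proof of Theorem 1.** The paths are a polynomial-size certificate, so the problem is in NP. Lemmas 4, 6 and 8 give NP-hardness. Planarity and the degree conditions were established in Section 3.4. ∎

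## 6. The dichotomy and the corollaries

**Proof of Theorem 2.** If $H$ is a star, the problem is an integral maximum-flow problem.

Suppose that $\mathcal C$ has bounded treewidth. Keep at most $|A(H)|$ copies of each parallel arc. For fixed $H$, the existence of the required paths is expressible in monadic second-order logic with quantification over arc sets. Every such property is decidable in polynomial time on graphs of bounded treewidth, by Courcelle's theorem [4].

Now suppose that neither condition holds. A minor-closed class of unbounded treewidth contains every planar graph [11], so it suffices to prove hardness on planar digraphs.

Since $H$ is not a star, it has arcs $u_1v_1$ and $u_2v_2$ with $u_1\ne u_2$ and $v_1\ne v_2$. To see this, take two arcs with different tails. If they have the same head, take a third arc with another head. Its tail differs from at least one of the first two tails.

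Let $S=\{u_1,v_2\}$. As $H$ is loopless, $u_1v_1$ leaves $S$ and $u_2v_2$ enters $S$. Let $p\ge1$ and $q\ge1$ be the numbers of arcs of $H$ leaving and entering $S$.

Take a planar instance $(D,s,t)$ of the $(p,q)$-round-trip problem. For every $u\in V(H)$ add a new vertex $\pi(u)$. Join it to $s$ if $u\in S$, and to $t$ otherwise, by $|A(H)|$ arcs in each direction. These arcs can be subdivided if a simple digraph is wanted. The result is planar.

Demands with both ends in $S$, or both outside $S$, can be routed using only new arcs. Each demand leaving $S$ requires an $s$–$t$ path in $D$, and each demand entering $S$ requires a $t$–$s$ path. There are enough new arcs to give every demand its own. The new instance is therefore feasible exactly when $D$ has a $(p,q)$-round trip. Theorem 1 gives NP-hardness, and membership in NP is clear. ∎

**Proof of Corollary 3.**

(1) Use Theorem 1 with $p=q=1$. Split $s$ into a source $s_1$ carrying its outgoing arc and a sink $t_2$ carrying its incoming arc. Likewise split $t$ into a sink $t_1$ and a source $s_2$. This preserves planarity and the answer. For $k>2$, add $k-2$ isolated arcs, each with its own terminal pair.

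(2) For $p=q=1$, the underlying graph of $D$ is simple and planar, with maximum degree at most four. For any such graph, one can find in polynomial time a subdivision that is a subgraph of a polynomial-size rectangular grid [15]. Scaling the drawing by two makes this subgraph induced.

Orient the subdivision as in $D$. Orient every grid edge with exactly one end in the subdivision away from that end. Orient the remaining edges arbitrarily. A directed path that leaves the subdivision cannot return to it, so the answer is unchanged.

(3) An immersion maps vertices injectively to vertices, and arcs to pairwise arc-disjoint paths with the corresponding ends. Use Theorem 1 with $p=q=3$. Only $s$ and $t$ have out-degree at least three, so they must be the images of the two vertices. An immersion therefore exists exactly when a $(3,3)$-round trip does. ∎

The construction places the terminals on two faces. It does not decide the complexity of two edge-disjoint paths in a planar digraph when all four terminals lie on one face.
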